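\documentclass[12pt]{amsart}
\usepackage{times,fullpage}
\usepackage{latexsym,amscd,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\dvol}{\,{d\textrm{vol}}}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Scalar curvature, degrees, and Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp lower bound for the $L^{n/2}$--norm of the scalar curvature of a manifold of dimension $n\leq 5$ that maps with non-zero degree to a manifold of non-positive curvature. It contains Schoen's conjecture on the volume of hyperbolic manifolds in dimensions four and five, with rigidity. In dimension four it gives a homotopy invariant obstruction to Einstein metrics which goes beyond Kotschick's entropy inequality~\cite{K}. For maps to complex hyperbolic surfaces, the constant $32/81$ supplied by the entropy is replaced by the optimal constant $1/2$, and we determine the case of equality.
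\end{abstract}

\maketitle

\section{Introduction}

The Hitchin--Thorpe inequality~\cite{HT} is proved by discarding the scalar curvature term in the Gauss--Bonnet formula of an Einstein four-manifold. Gromov~\cite{gromov} saw that a large fundamental group forces this term to be large. The strongest homotopy invariant obstruction obtained along these lines is due to Kotschick~\cite{K}: a closed oriented Einstein four-manifold $X$ satisfies
\begin{equation}\label{e:K}
\chi(X)\geq\frac32|\sigma(X)|+\frac{1}{108\pi^2}\lambda(X)^4 \ ,
\end{equation}
where $\lambda(X)$ is the minimal volume entropy. Through the work of Besson--Courtois--Gallot~\cite{BCG}, this contains Sambusetti's obstructions~\cite{S} for manifolds mapping to real or complex hyperbolic manifolds.

The entropy enters~\eqref{e:K} through Bishop's inequality, and this has two drawbacks. Bishop's inequality is sharp only in constant curvature. It also needs a bound on the Ricci tensor, although the term to be estimated involves only the scalar curvature. In this paper we estimate that term directly.

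In Section~\ref{s:chain} we define a homotopy invariant $\kappa(M)$, using the maps from $M$ to manifolds of non-positive sectional curvature, and compare it with the entropy. In Section~\ref{s:Bochner} we prove a Bochner formula for the volume element of the graph of a map. It is adapted to maps minimizing a smoothed trace norm of the differential, and for steep graphs the curvature of the domain enters it only through the scalar curvature. In Section~\ref{s:exist} we show that smooth maps of this kind exist in dimensions at most five.

In Section~\ref{s:degree} we deduce that every metric $g$ on a manifold $M$ of dimension $3\leq n\leq 5$ satisfies
$$
\int_M (s_g^-)^{n/2}\dvol_g\geq\kappa(M) \ ,
$$
where $s_g^-=\max\{-s_g,0\}$ is the negative part of the scalar curvature. In particular, if $M$ has a map of degree $d$ to a non-positively curved Einstein manifold $(Y,h)$, then
$$
\int_M (s_g^-)^{n/2}\dvol_g\geq |d|\int_Y|s_h|^{n/2}\dvol_h \ .
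$$
For $M=Y$ hyperbolic this was conjectured by Schoen~\cite{Schoen}; see~\cite{CJ} for a recent discussion. The conjecture was known in dimension three by Perelman's work, cf.~\cite{A}, for metrics near the hyperbolic one~\cite{BCG0}, and with Ricci curvature in place of scalar curvature~\cite{BCG}. LeBrun~\cite{L1,L2} proved the analogous statement for K\"ahler--Einstein surfaces by Seiberg--Witten theory, which depends on the smooth structure of $M$. A recent preprint of OpenAI~\cite{O} bounds the same integral below by a multiple of the simplicial volume in all dimensions, with an unspecified constant.

In Section~\ref{s:Einstein} we return to Einstein four-manifolds, and strengthen~\eqref{e:K} to
$$
\chi(X)\geq\frac32|\sigma(X)|+\max\left\{\frac{1}{108\pi^2}\lambda(X)^4 \ , \ \frac{1}{192\pi^2}\kappa(X)\right\} \ .
$$
The new term comes from an inequality valid for all metrics. If $X$ has a map of degree $d\neq0$ to a complex hyperbolic surface $Y$, we obtain
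$$
\chi(X)\geq\frac32|\sigma(X)|+\frac12|d|\,\chi(Y) \ ,
$$
with equality exactly for the $|d|$--sheeted coverings of $Y$. The constant in~\cite{S,K} is $32/81$.

Our results have two limitations, which we discuss at the end of the paper. The method stops at dimension five, and it says nothing new about manifolds with $\kappa=0$, whose entropy may still be positive.

\section{Entropies and curvature integrals}\label{s:chain}

All manifolds are closed, connected and oriented. For $M$ of dimension $3\leq n\leq5$ we shall have the inequalities
\begin{equation}\label{e:chain}
\kappa(M)\leq\inf_g\int_M(s_g^-)^{n/2}\dvol_g\leq\big(n(n-1)\big)^{n/2}\,\textrm{MinVol}(M) \ .
\end{equation}
The first is Theorem~\ref{t:degree} below. The second is clear from the definition of the minimal volume as the infimum of the volumes of metrics with $|K_g|\leq1$.

\subsection{Volume entropy}
Let $\lambda(M,g)$ be the exponential growth rate of the volume of balls in the universal covering, and $\lambda(M)$ its infimum over metrics of volume one. By Brunnbauer's theorem~\cite{br}, $\lambda(M)$ is homologically invariant: it depends only on the image of $[M]$ in $H_n(B\pi_1(M))$. If $h$ is an Einstein metric with $s_h<0$ on a four-manifold $Y$, then Bishop's inequality gives
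\begin{equation}\label{e:Bishop}
\frac{1}{108\pi^2}\lambda(Y)^4\leq\frac{1}{192\pi^2}\int_Ys_h^2\dvol_h \ .
\end{equation}
By the rigidity theorem of Ledrappier and Wang~\cite{LW}, this is strict unless $h$ has constant curvature; see~\cite{K}.

\subsection{Curvature volume}
Let $(Y,h)$ be an $n$--manifold of non-positive sectional curvature. For an orthogonal basis $\bar e_1,\dots,\bar e_n$ of $T_yY$ put $k_{ij}=-K_h(\bar e_i,\bar e_j)\geq0$. Define
$$
\kappa_h(y)=\inf\sum_{i\neq j}k_{ij}\beta_i\beta_j \ ,
$$
where the infimum is over all such bases and all positive $\beta_i$ with $\beta_1\cdots\beta_n=1$. Sums over $i\neq j$ always run over ordered pairs.

\begin{lem}\label{l:kappa}
The function $\kappa_h$ is continuous, and $0\leq\kappa_h\leq|s_h|$. It is positive wherever $h$ has negative sectional curvature. If $h$ is Einstein, then $\kappa_h=|s_h|$.
\end{lem}
\begin{proof}
Consider the infimum over the $\beta_i$ as a function of the non-negative numbers $k_{ij}$. It is upper semicontinuous because it is an infimum of linear functions. It is lower semicontinuous because it is monotone and homogeneous. Minimizing over the compact set of orthonormal bases preserves continuity. Taking $\beta_i=1$ gives $\kappa_h\leq|s_h|$, and the arithmetic-geometric mean inequality gives $\kappa_h\geq n(n-1)\min|K_h|$ at each point. If $h$ is Einstein with $s_h<0$, then $\sum_{j\neq i}k_{ij}=|s_h|/n$ for every $i$, so the weighted form of that inequality gives
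\begin{equation}\label{e:AMGM}
\sum_{i\neq j}k_{ij}\beta_i\beta_j\geq|s_h|\prod_{i\neq j}(\beta_i\beta_j)^{k_{ij}/|s_h|}=|s_h|\,(\beta_1\cdots\beta_n)^{2/n}
\end{equation}
for all positive $\beta_i$.
\end{proof}

\begin{defn}
The curvature volume of an $n$--manifold $M$ is
$$
\kappa(M)=\sup\ |\deg f|\int_Y\kappa_h^{n/2}\dvol_h \ ,
$$
the supremum being over all maps $f$ from $M$ to $n$--manifolds $(Y,h)$ with $K_h\leq0$.
\end{defn}

The targets are aspherical, so $\kappa(M)$ is homologically invariant. If $(Y,h)$ is a non-positively curved Einstein four-manifold, then~\eqref{e:chain} and Lemma~\ref{l:kappa} give $\kappa(Y)=\int_Ys_h^2\dvol_h$. Thus~\eqref{e:Bishop} compares $\lambda(Y)$ with $\kappa(Y)$. For locally symmetric $Y$ the values are as follows, the entropies being those computed in~\cite{BCG,Me}:
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccc}
\tilde Y & \mathbb{R}H^4 & \mathbb{C}H^2 & \mathbb{R}H^2\times\mathbb{R}H^2\\ \hline
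\lambda(Y)^4/108\pi^2 & \chi(Y) & \frac{32}{81}\chi(Y) & \frac{4}{27}\chi(Y)\\
\kappa(Y)/192\pi^2 & \chi(Y) & \frac12\chi(Y) & \frac13\chi(Y)
\end{array}
$$

\section{A Bochner formula for graphs}\label{s:Bochner}

Let $f\colon M\to N$ be any smooth map between Riemannian $n$--manifolds. Set
$$
P=(1+df^*df)^{1/2} \ ,\quad G=P^{-2} \ ,\quad w=\log\det P \ ,\quad U=df\circ P^{-1} \ ,\quad \tau=\Div U \ .
$$
Then $e^w$ is the volume element of the graph of $f$, and $U^*U=1-G$. The tensor $U$ is the gradient of $\tr P$ as a function of $df$, and $\tau$ is a section of $f^*TN$.

In an orthonormal frame $e_i$ we write $f_i=df(e_i)$, $f_{ij}=\nabla df(e_i,e_j)$ and $U_i=U(e_i)$. At a given point we choose the $e_i$, and an orthonormal basis $\bar e_i$ of the target, so that $f_i=a_i\bar e_i$ with $a_i\geq0$. The eigenvalues of $P$ are $p_i=(1+a_i^2)^{1/2}$. Put
$$
S^k_{ij}=\frac{\langle f_{ij},\bar e_k\rangle}{p_ip_jp_k} \ ,\qquad H^k=\sum_iS^k_{ii} \ ,\qquad U^k_{ij}=\langle(\nabla_iU)(e_j),\bar e_k\rangle \ .
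$$
Here $S$ and $H$ are the second fundamental form and the mean curvature of the graph. Differentiating $P^2=1+df^*df$ and $UP=df$ gives
$$
(\nabla_iP)_{jk}=p_ip_jp_k\frac{a_kS^k_{ij}+a_jS^j_{ik}}{p_j+p_k} \ ,\qquad p_jU^k_{ij}+\frac{a_k}{p_k}(\nabla_iP)_{jk}=p_ip_jp_kS^k_{ij} \ ,
$$
and so
\begin{equation}\label{e:dU}
U^k_{ij}=p_i\big(c_{jk}S^k_{ij}-t_{jk}S^j_{ik}\big) \ ,\qquad c_{jk}=\frac{1+p_jp_k}{p_j+p_k} \ ,\quad t_{jk}=\frac{a_ja_k}{p_j+p_k} \ .
\end{equation}
Note that $c_{jk}^2-t_{jk}^2=1$ and $1\leq c_{jk}\leq\min\{p_j,p_k\}$. The same calculation shows that the Hessian of $\tr P$ with respect to $df$ is the quadratic form
\begin{equation}\label{e:Hess}
E\mapsto\sum_{j,k}\frac{c_{jk}E_{kj}^2-t_{jk}E_{kj}E_{jk}}{p_jp_k} \ ,
\end{equation}
which is positive definite.

\subsection{The formula}
Let $K^M_{ij}$ and $K^N_{ij}$ be the sectional curvatures of $e_i\wedge e_j$ and $\bar e_i\wedge\bar e_j$.

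\begin{prop}\label{p:Bochner}
Every smooth map satisfies
\begin{equation}\label{e:Bochner}
2\Div(G\nabla w)+\langle G\nabla w,\nabla w\rangle=|\tau|^2+2\langle U,\nabla\tau\rangle+Q+\cR \ ,
\end{equation}
where
\begin{align*}
Q&=\sum_{i,j,k}\big(U^k_{ij}U^k_{ji}+a_ja_kS^k_{ij}S^j_{ik}\big)+|S|^2-|H|^2 \ ,\\
\cR&=\sum_{i\neq j}K^M_{ij}\Big(1-\frac{1}{p_i^2p_j^2}\Big)-\sum_{i\neq j}K^N_{ij}\frac{a_i^2a_j^2}{p_ip_j}\Big(1+\frac{1}{p_ip_j}\Big) \ .
\end{align*}
\end{prop}

\begin{rem}
For a real-valued function in place of $f$, the corresponding formula is a case of the identity of Schoen and Yau for Jang's equation~\cite{SY}. A weighted form of their identity is applied to one coordinate at a time in~\cite[Section~3]{O}. We treat all coordinates at once, and this is what brings in the curvature of the target. For this purpose the right generalization of the area integrand is $\tr P$, rather than $\det P$.
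\end{rem}

\begin{proof}[Proof of Proposition~\ref{p:Bochner}]
We compute $\Div\Div G$ in two ways. Repeated indices are summed in tensorial expressions. A section $V$ of $T^*M\otimes f^*TN$ satisfies the Ricci identity
$$
(\nabla_j\nabla_iV-\nabla_i\nabla_jV)(e_k)=R^N(f_j,f_i)V(e_k)-V\big(R^M(e_j,e_i)e_k\big) \ .
$$
Since $\delta_{ij}-G_{ij}=\langle U_i,U_j\rangle$, we have $-\Div\Div G=\nabla_j\big(\langle\tau,U_j\rangle+\langle U_i,\nabla_iU_j\rangle\big)$. Applying the Ricci identity to $\nabla_j\nabla_iU_j$ we find
\begin{equation}\label{e:first}
\begin{split}
-\Div\Div G={}&|\tau|^2+2\langle U,\nabla\tau\rangle+\sum_{i,j,k}U^k_{ij}U^k_{ji}\\
&+\sum_{i\neq j}\Big(K^M_{ij}\big(1-p_i^{-2}\big)-K^N_{ij}\frac{a_i^2a_j^2}{p_ip_j}\Big) \ .
\end{split}
\end{equation}

On the other hand, $G$ is the inverse of $\delta_{ij}+\langle f_i,f_j\rangle$, so that
$$
\nabla_jG_{ik}=-G_{il}\big(\langle f_{jl},f_m\rangle+\langle f_{jm},f_l\rangle\big)G_{mk} \ ,\qquad \nabla_lw=G_{ik}\langle f_{il},f_k\rangle \ .
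$$
With $\eta=G_{ik}f_{ik}=\sum_kp_kH^k\bar e_k$ this gives
\begin{equation}\label{e:divG}
-\Div G=G\nabla w+G\,df^*\eta=2G\nabla w+Z \ ,
\end{equation}
where $Z_j=(G_{jl}G_{ik}-G_{jk}G_{il})\langle f_{ik},f_l\rangle$. There are three kinds of terms in $\Div Z$.

The coefficient in $Z_j$ is skew in $i$ and $j$. Hence, by the Ricci identity, differentiating $f_{ik}$ contributes
$$
\cR'=\sum_{i\neq j}\frac{K^N_{ij}a_i^2a_j^2-K^M_{ij}a_j^2}{p_i^2p_j^2} \ .
$$
Differentiating $f_l$ contributes $\sum_kp_k^2\big((H^k)^2-\sum_{i,j}(S^k_{ij})^2\big)$. To differentiate the coefficient, put
$$
\gamma_{ijk}=a_kS^k_{ij} \ ,\quad u_l=\sum_i\gamma_{iil}=a_lH^l \ ,\quad v_l=\sum_i\gamma_{ili}=\frac{\nabla_lw}{p_l} \ ,\quad \Gamma=\sum_{i,j,k}\gamma_{ijk}\gamma_{ikj} \ .
$$
Then
\begin{align*}
\nabla_j(G_{jl}G_{ik})\langle f_{ik},f_l\rangle&=-\langle u+v,u\rangle-2\Gamma \ ,\\
\nabla_j(G_{jk}G_{il})\langle f_{ik},f_l\rangle&=-\langle u+v,v\rangle-|\gamma|^2-\Gamma \ ,
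\end{align*}
and the difference is $|v|^2-|u|^2+|\gamma|^2-\Gamma$. Adding the three contributions and using $p_k^2-a_k^2=1$, we obtain
$$
-\Div\Div G=2\Div(G\nabla w)+\langle G\nabla w,\nabla w\rangle+|H|^2-|S|^2-\Gamma+\cR' \ .
$$
Comparison with~\eqref{e:first} gives~\eqref{e:Bochner}.
\end{proof}

\subsection{The quadratic term}
The restriction on the dimension comes from the next lemma.

\begin{lem}\label{l:Q}
If $n\leq5$, then $Q\geq\frac{1}{20}|S|^2-4|\tau|^2$.
\end{lem}
\begin{proof}
We group the terms of $Q+|H|^2$ according to the unordered triple of indices.

Consider first three distinct indices, say $1,2,3$. Put $x_1=S^1_{23}$, $x_2=S^2_{31}$, $x_3=S^3_{12}$. By~\eqref{e:dU}, the terms not coming from $|S|^2$ add up to twice
\begin{equation}\label{e:triple}
\sum_{\textrm{cyclic}}\Big(p_2p_3(c_{12}x_1-t_{12}x_2)(c_{13}x_1-t_{13}x_3)+a_1a_2x_1x_2\Big) \ .
\end{equation}
Let $D=p_1p_2p_3/\big((p_1+p_2)(p_2+p_3)(p_3+p_1)\big)$. The coefficient of $x_1x_2$ in~\eqref{e:triple} is
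$$
-p_2p_3t_{12}c_{13}-p_1p_3t_{12}c_{23}+p_1p_2t_{13}t_{23}+a_1a_2=-2Da_1a_2a_3^2 \ ,
$$
as one sees by clearing denominators. The coefficient of $x_1^2$ is
$$
p_2p_3c_{12}c_{13}\geq Dp_1p_2p_3(p_2+p_3)\geq D\Big(\frac{p_1}{p_2}+\frac{p_1}{p_3}\Big)a_2^2a_3^2 \ .
$$
With $y_1=a_2a_3x_1$, and $y_2$, $y_3$ defined cyclically,~\eqref{e:triple} is therefore at least
$$
D\sum_{i<j}\Big(\frac{p_i}{p_j}y_i^2+\frac{p_j}{p_i}y_j^2-2y_iy_j\Big)\geq0 \ .
$$

Now fix $k$, and let $E_i$ be the sum of the terms with indices $\{k,i,i\}$. We claim that $E_i$ is at least the corresponding part of $|S|^2$, and that
\begin{equation}\label{e:claim}
\big(5S^k_{ii}-2U^k_{ii}\big)^2\leq\tfrac92E_i \ .
\end{equation}
For $i=k$ both statements follow from $U^k_{kk}=S^k_{kk}$ and $E_k=(2+a_k^2)(S^k_{kk})^2$. For $i\neq k$ write $x=S^k_{ii}$, $y=S^i_{ik}$, $z=U^k_{ii}$, $c=c_{ik}$ and $t=t_{ik}$. By~\eqref{e:dU},
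$$
z=p_i(cx-ty) \ ,\qquad U^i_{ik}=p_i(cy-tx) \ ,\qquad U^i_{ki}=p_ky/p_i \ .
$$
As $a_ia_k=(p_i+p_k)t$, this gives
$$
E_i=z^2+x^2+2p_it\,xy+(2p_kc+a_i^2+2)y^2 \ .
$$
Put $\rho=1/(p_ic)\in(0,1]$ and $u=ty/c$. Then $x=\rho z+u$, and
$$
E_i=(z+u)^2+x^2+\Big(\frac2\rho-1\Big)u^2+(2p_kc+a_i^2+2)y^2\geq x^2+2y^2 \ .
$$
This is the first statement. From $1\leq c\leq\min\{p_i,p_k\}$ we get
$$
2p_kc+a_i^2+2\geq c^2+p_i^2+2\geq\frac2\rho+2 \ ,\qquad u^2=(1-c^{-2})y^2\leq(1-\rho)y^2 \ .
$$
Since $(2-\rho)(1-\rho)+2+2\rho\geq3$, it follows that
$$
E_i\geq\frac{(z+u+\rho x)^2}{1+\rho^2}+\frac{3u^2}{\rho(1-\rho)} \ .
$$
If $\rho=1$, then $u=0$ and the last term is omitted. We apply the Cauchy--Schwarz inequality to the identity
$$
(1+\rho^2)(5x-2z)=(5\rho-2)(z+u+\rho x)+(7-3\rho)u
$$
and obtain
$$
(5x-2z)^2\leq\frac{(5\rho-2)^2+\frac{49}{3}\rho(1-\rho)}{1+\rho^2}\,E_i \ .
$$
This proves~\eqref{e:claim}, because $\frac92(1+\rho^2)-(5\rho-2)^2=\frac12(1-\rho)(1+41\rho)$.

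The components of $\tau$ are $\tau^k=\sum_iU^k_{ii}$. For $n\leq5$, the inequalities~\eqref{e:claim} imply
$$
\big(H^k-\tfrac25\tau^k\big)^2\leq\tfrac{9n}{50}\sum_iE_i\leq\tfrac{9}{10}\sum_iE_i \ .
$$
Hence
$$
(H^k)^2\leq\tfrac{19}{18}\big(H^k-\tfrac25\tau^k\big)^2+19\big(\tfrac25\tau^k\big)^2\leq\tfrac{19}{20}\sum_iE_i+4(\tau^k)^2 \ .
$$
Summing over $k$ completes the proof.
\end{proof}

\section{Estimates and existence}\label{s:exist}

In this section $(M,g)$ and $(Y,h)$ have dimension $3\leq n\leq5$, and $K_h\leq0$. By the theorem of Eells and Sampson~\cite{ES}, every homotopy class of maps $M\to Y$ contains a smooth harmonic map $f_0$. Fix a lift $\tilde f_0\colon\tilde M\to\tilde Y$. We consider maps $f$ together with lifts $\tilde f$ that are equivariant for the same homomorphism as $\tilde f_0$. All of them are homotopic to $f_0$. Put
$$
\xi=-\exp_{\tilde f}^{-1}(\tilde f_0) \ ,\qquad \delta=|\xi|_h=\dist(\tilde f,\tilde f_0) \ .
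$$
Then $\xi$ descends to a smooth section of $f^*TY$.

We apply Section~\ref{s:Bochner} with $N=(Y,\theta^2h)$, where $\theta>0$. Thus $a_i=\theta b_i$, where the $b_i$ are the singular values of $df$ with respect to $h$, and
\begin{equation}\label{e:R}
\cR=s_g-\sum_{i\neq j}\frac{K^M_{ij}}{p_i^2p_j^2}+\sum_{i\neq j}k_{ij}\,b_ib_j\,\frac{a_ia_j}{p_ip_j}\Big(1+\frac{1}{p_ip_j}\Big) \ .
\end{equation}
In particular $\cR$ is bounded below in terms of $g$ alone. For $\alpha>0$ we study the equation
\begin{equation}\label{e:eq}
\Div U=\alpha\,\xi \ .
\end{equation}
It is the Euler--Lagrange equation of
\begin{equation}\label{e:functional}
\int_M\Big(\frac{\tr P-n}{\theta^2}+\frac\alpha2\delta^2\Big)\dvol_g \ .
\end{equation}
The right-hand side of~\eqref{e:eq} plays the role of the capillary term in~\cite{SY}. Throughout we write $\varepsilon=\alpha\theta$.

\subsection{The maximum principle}
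In the next lemma $\theta\geq\theta_0>0$. The constant $C$ depends only on $g$, $h$, $f_0$ and $\theta_0$, and the constant $C_\varphi$ only on $h$ and $\varphi$.

\begin{lem}\label{l:max}
Let $f$ be a smooth solution of~\eqref{e:eq}, and let $\varphi\in C^\infty(Y)$. Then $\delta^2\leq C(1+1/\varepsilon)$ on $M$. At a maximum point of $w+\varphi\circ f$ we have
\begin{equation}\label{e:max}
2\varepsilon\sum_ib_i+\cR\leq C(\varepsilon+\varepsilon^2)+C_\varphi\theta^{-2} \ ,
\end{equation}
where $C_\varphi=0$ if $\varphi=0$.
\end{lem}
\begin{proof}
Let $L$ be the Lipschitz constant of $f_0$ with respect to $h$, and $\Lambda=n(L+1/\theta_0)$. On $\tilde Y$ the Hessian of $\frac12\dist(\cdot,y_0)^2$ is at least $h$, and $\exp_y^{-1}$ is $1$--Lipschitz. Hence $h(f_i,\nabla_i\xi)\geq b_i^2-Lb_i$ for each $i$. Since $U_i=f_i/p_i$, $a_i/p_i\leq1$ and $a_i^2/p_i\geq a_i-1$, we get
\begin{equation}\label{e:conv}
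\theta\sum_ih(U_i,\nabla_i\xi)\geq\sum_ib_i-\Lambda \ .
\end{equation}

Let $v=(1+\delta^2)^{1/2}$. Then $v\nabla_iv$ differs from $h(f_i,\xi)$ by at most $L\delta$. It follows that $\theta\sum_ih(U_i,\xi)\nabla_iv\geq-nLv$. We pair~\eqref{e:eq} with $\theta v^q\xi$, where $q\geq0$, and integrate by parts. This gives
$$
\varepsilon\int_Mv^q\delta^2+\int_Mv^q\sum_ib_i\leq(q+1)\Lambda\int_Mv^q \ .
$$
For $q=0$ we find $\int\delta^2\leq C/\varepsilon$. As $|\nabla v|\leq L+\sum b_i$, we also find $\int|\nabla v^q|\leq Cq^2\int v^q$ for $q\geq1$. The Sobolev inequality for $W^{1,1}$ now gives
$$
\|v\|_{L^{qn/(n-1)}}\leq(Cq^2)^{1/q}\|v\|_{L^q} \ .
$$
Iterating from $q=2$ yields $\max v\leq C\|v\|_{L^2}$, which is the bound for $\delta$.

With respect to $\theta^2h$ we have $|\tau|=\varepsilon\delta$, and $\langle U,\nabla\tau\rangle$ is $\varepsilon$ times the left-hand side of~\eqref{e:conv}. Proposition~\ref{p:Bochner} and Lemma~\ref{l:Q} therefore give
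\begin{equation}\label{e:sub}
2\Div(G\nabla w)+\langle G\nabla w,\nabla w\rangle\geq\tfrac{1}{20}|S|^2+2\varepsilon\sum_ib_i+\cR-C(\varepsilon+\varepsilon^2) \ .
\end{equation}
For $\varphi=0$ this proves~\eqref{e:max}. In general, at a maximum of $w+\varphi\circ f$ we have
$$
\nabla w=-\nabla(\varphi\circ f) \ ,\qquad \Div(G\nabla w)\leq-\Div\big(G\nabla(\varphi\circ f)\big) \ .
$$
Since $b_i\leq p_i/\theta$, the first relation gives $\langle G\nabla w,\nabla w\rangle\leq C_\varphi\theta^{-2}$. By~\eqref{e:divG},
$$
\Div\big(G\nabla(\varphi\circ f)\big)=\sum_i\frac{\nabla^2\varphi(f_i,f_i)}{p_i^2}+\sum_k\frac{H^k}{p_k}d\varphi(\bar e_k)-\langle G\nabla w,\nabla(\varphi\circ f)\rangle \ .
$$
The vectors $\bar e_k$ have $h$--length $1/\theta$. So the left-hand side of~\eqref{e:sub} is at most $C_\varphi(\theta^{-2}+\theta^{-1}|S|)$ at the maximum. The term linear in $|S|$ is absorbed by $\frac1{20}|S|^2$.
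\end{proof}

\subsection{Compactness}
Inequality~\eqref{e:sub} also controls second derivatives. The way we use it is familiar from the regularity theory of harmonic maps and minimal graphs, cf.~\cite{HJW}. The last step is the classical freezing argument for elliptic systems, cf.~\cite[Chapter~VI]{Gi}.

\begin{lem}\label{l:compact}
Fix $\alpha>0$ and $0<\theta_0<\theta_1$. The smooth solutions of~\eqref{e:eq} with $\theta\in[\theta_0,\theta_1]$ have uniformly bounded $\delta$, and uniformly bounded derivatives of every order.
\end{lem}
\begin{proof}
In this proof constants may also depend on $\alpha$ and $\theta_1$. Lemma~\ref{l:max} with $\varphi=0$ bounds $\delta$, and it bounds the $b_i$ at a maximum of $w$. So $w$ is bounded. As $1\leq p_i\leq e^w$, the differential $df$ is bounded everywhere, and $G$ is uniformly elliptic. By~\eqref{e:sub}, the bounded function $F=e^{w/2}$ satisfies
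$$
\Div(G\nabla F)\geq C^{-1}|\nabla df|^2-C \ .
$$

Consider small concentric coordinate balls $B_r$. On $B_{4r}$ the function $\psi=\sup_{B_{4r}}F-F+r^2$ is bounded, is at least $r^2$, and satisfies
\begin{equation}\label{e:super}
\Div(G\nabla\psi)\leq C-C^{-1}|\nabla df|^2 \ .
\end{equation}
The weak Harnack inequality~\cite[Theorem~8.18]{GT} gives
$$
\int_{B_{2r}}\psi^2\leq C\int_{B_{2r}}\psi\leq Cr^n\inf_{B_r}\psi \ .
$$
Let $\zeta$ be a cut-off function supported in $B_{2r}$, with $\zeta=1$ on $B_r$ and $|\nabla\zeta|\leq C/r$. Testing~\eqref{e:super} with $\zeta^2/\psi$ gives $\int\zeta^2|\nabla\psi|^2\psi^{-2}\leq Cr^{n-2}$. Testing it with $\zeta^2$ and using the Cauchy--Schwarz inequality then gives
$$
r^{2-n}\int_{B_r}|\nabla df|^2\leq Cr^2+Cr^{1-n}\int\zeta|\nabla\psi|\leq C\Big(\sup_{B_{4r}}F-\sup_{B_r}F+r^2\Big)^{1/2} \ .
$$
Write $f$ in local coordinates, let $A_r$ be the mean value of $Df$ on $B_r$, and put
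$$
\Phi(r)=r+r^{-n}\int_{B_r}|Df-A_r|^2 \ .
$$
Along the radii $4^{-j}r_0$ the differences of suprema above have a bounded sum. By the Poincar\'e inequality we conclude: for every $\omega>0$ there is a uniform $r_1>0$ such that, for every center, $\Phi(r)\leq\omega$ for some $r\geq r_1$.

In coordinates~\eqref{e:eq} has the form $D_iV^i(x,f,Df)=W(x,f,Df)$. On the relevant range of arguments $V$ and $W$ are smooth with uniform bounds, and by~\eqref{e:Hess} the derivative of $V$ in its last argument is uniformly positive definite. Suppose $\Phi(r)\leq1$. Caccioppoli's inequality for the differentiated system gives $r^{2-n}\int_{B_{r/2}}|D^2f|^2\leq C\Phi(r)$. Since $Df$ is bounded and $W^{1,2}\subset L^3$, we get
$$
r^{-n}\int_{B_{r/2}}|Df-A_r|^4\leq C\Phi(r)^{3/2} \ .
$$
Freeze $x$ and $f$ at the center and linearize $V$ at $A_r$. Then $f$ solves a strongly elliptic system with constant coefficients whose right-hand side is $\Div O(|Df-A_r|^2+r)+O(1)$. Let $f'$ solve the homogeneous system on $B_{r/2}$ with the boundary values of $f$. The energy estimate gives $r^{-n}\int_{B_{r/2}}|Df-Df'|^2\leq C\Phi(r)^{3/2}$. Together with the interior estimates for $f'$ this yields
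$$
\Phi(tr)\leq C\big(t+t^{-n}\Phi(r)^{1/2}\big)\Phi(r)\qquad\textrm{for }0<t\leq\tfrac14 \ .
$$
Choose first $t$ and then $\omega$ so small that $\Phi(r)\leq\omega$ implies $\Phi(tr)\leq\frac12\Phi(r)$. Iteration and Campanato's criterion give a uniform H\"older bound for $Df$. The Schauder estimates for strongly elliptic systems bound all higher derivatives.
\end{proof}

\subsection{Existence}

\begin{prop}\label{p:exist}
Equation~\eqref{e:eq} has a smooth solution for all $\alpha>0$ and $\theta>0$.
\end{prop}
\begin{proof}
Fix $\alpha$. The equation and the functional~\eqref{e:functional} extend smoothly to $\theta=0$. There $U=df$, and the harmonic map $f_0$ is a solution.

At any solution, consider the second variation of~\eqref{e:functional} along $\exp_f(tV)$. Its integrand has three terms. The first is a positive definite form in $\nabla V$, by~\eqref{e:Hess}. The second is $-\sum_ip_i^{-1}h(R^Y(V,f_i)f_i,V)\geq0$. The third comes from $\delta^2$ and is at least $\alpha|V|^2$. So the linearization of~\eqref{e:eq} is strongly elliptic, self-adjoint and injective. It is therefore an isomorphism between the usual H\"older spaces.

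By the implicit function theorem and elliptic regularity, the set of $\theta\in[0,\infty)$ for which there is a smooth solution is open. It contains $0$, and it is closed by Lemma~\ref{l:compact}.
\end{proof}

\section{Scalar curvature and degree}\label{s:degree}

We now let $\theta$ tend to infinity. As in the Schwarz lemma for volume forms in K\"ahler geometry~\cite{Yau}, the Jacobian is estimated at its maximum.

\begin{thm}\label{t:degree}
Let $(M,g)$ and $(Y,h)$ be closed oriented Riemannian manifolds of dimension $3\leq n\leq5$, with $K_h\leq0$. If there is a map $M\to Y$ of degree $d$, then
\begin{equation}\label{e:degree}
\int_M(s_g^-)^{n/2}\dvol_g\geq|d|\int_Y\kappa_h^{n/2}\dvol_h \ .
\end{equation}

Suppose that $n\geq4$, that $d\neq0$, and that $h$ is Einstein with $K_h<0$. Then equality holds if and only if $(M,g)$ is homothetic to a $|d|$--sheeted Riemannian covering of $(Y,h)$.
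\end{thm}

\begin{proof}[Proof of the inequality]
Assume first that $s_g\geq-1$. We show that
\begin{equation}\label{e:vol}
\Vol(M,g)\geq|d|\int_Y\kappa_h^{n/2}\dvol_h \ .
\end{equation}
Fix $0<\varepsilon\leq1$. By Lemma~\ref{l:kappa} there is a smooth $\varphi$ with $\kappa_h^{n/2}\leq e^\varphi\leq\kappa_h^{n/2}+\varepsilon^{n+1}$. For $\theta\geq1$ let $f$ solve~\eqref{e:eq} with $\alpha=\varepsilon/\theta$ in the given homotopy class. Let $J$ be its Jacobian with respect to $g$ and $h$, and let $x_\theta$ be a maximum point of $w+\varphi\circ f$. Since $|J|\leq\theta^{-n}e^w$, we have
$$
|d|\int_Ye^\varphi\dvol_h\leq\int_Me^{\varphi\circ f}|J|\dvol_g\leq\Vol(M,g)\,e^{\varphi(f(x_\theta))}\prod_i\big(b_i(x_\theta)^2+\theta^{-2}\big)^{1/2} \ .
$$
By~\eqref{e:max} there is a sequence $\theta\to\infty$ along which $f(x_\theta)\to y$ and $b_i(x_\theta)\to\beta_i\leq C/\varepsilon$. Here $C$ is independent of $\varepsilon$ and $\varphi$. We claim that
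$$
\kappa_h(y)\,(\beta_1\cdots\beta_n)^{2/n}\leq1+C\varepsilon \ .
$$
This is trivial if some $\beta_i$ vanishes. Otherwise $p_i\to\infty$ and $a_i/p_i\to1$ at $x_\theta$ for all $i$. The claim then follows from~\eqref{e:R}, \eqref{e:max} and the definition of $\kappa_h$. Consequently
$$
e^{\varphi(y)}\beta_1\cdots\beta_n\leq(1+C\varepsilon)^{n/2}+C^n\varepsilon \ ,
$$
and letting $\varepsilon\to0$ proves~\eqref{e:vol}.

Now let $g$ be arbitrary. We may assume that the right-hand side of~\eqref{e:degree} is positive. By~\eqref{e:vol} and scaling, $M$ has no metric of non-negative scalar curvature. The solution of the Yamabe problem, cf.~\cite{LP}, therefore gives a metric $\hat g=u^{4/(n-2)}g$ with $s_{\hat g}=-1$. By H\"older's inequality,
$$
\Vol(M,\hat g)=-\int_M\Big(\frac{4(n-1)}{n-2}|du|^2+s_gu^2\Big)\dvol_g\leq\|s_g^-\|_{L^{n/2}}\Vol(M,\hat g)^{(n-2)/n} \ .
$$
So~\eqref{e:vol} for $\hat g$ implies~\eqref{e:degree} for $g$. Equality forces $u$ to be constant.
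\end{proof}

\begin{proof}[Proof of rigidity]
Coverings give equality by Lemma~\ref{l:kappa}. Conversely, assume equality. By the last sentence of the previous proof we can normalize so that $s_g=s_h=-1$, $d>0$ and $\Vol(M,g)=d\Vol(Y,h)$. Let $f$ solve~\eqref{e:eq} with $\varepsilon=\theta^{-5/2}$, and let $\theta\to\infty$. The Jacobian $J$ has mean value $1$. We first show that $\Lambda^{n-1}df$ is close to an isometry, and then pass to a limit of the fibers of $f$.

At a maximum point of $w$ we have $p_1\cdots p_n\geq\theta^n$. Order the $p_i$ decreasingly and apply~\eqref{e:max} with $\varphi=0$. It gives $p_1\leq C\theta^{7/2}$. As $n\geq4$, we must have $a_2>1$ for large $\theta$. The $k_{ij}$ are bounded below by a positive constant, so~\eqref{e:R} and~\eqref{e:max} now give $p_1p_2\leq C\theta^2$. This implies successively $p_2\leq C\theta$, $p_n\geq\theta/C$ and $p_1\leq C\theta$. Thus~\eqref{e:max} becomes
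$$
\sum_{i\neq j}k_{ij}\frac{p_ip_j}{\theta^2}\Big(1-\frac1{p_i^2}\Big)\Big(1-\frac1{p_j^2}\Big)\Big(1+\frac1{p_ip_j}\Big)\leq1+O(\theta^{-5/2}) \ .
$$
Any limit $(\beta_i)$ of $(p_i/\theta)$ has product at least $1$, and so gives equality in~\eqref{e:AMGM}. Then $\beta_i\beta_j=1$ for all $i\neq j$, and hence $\beta_i=1$. The product of the three brackets is therefore $1-\theta^{-2}+o(\theta^{-2})$. Using~\eqref{e:AMGM} once more we obtain $(\det P)^{2/n}\leq\theta^2+1+o(1)$ at the maximum of $w$, and so on all of $M$.

Let $\nu_i=\prod_{j\neq i}b_j$ be the singular values of $\Lambda^{n-1}df$. Uniformly on $M$,
$$
J^2+\theta^{-2}\sum_i\nu_i^2\leq\prod_i(b_i^2+\theta^{-2})\leq1+(n+o(1))\theta^{-2} \ .
$$
Since $J$ has mean value $1$, it follows that $J\to1$ in $L^2$, and that the mean value of $\sum\nu_i^2$ is at most $n+o(1)$. As $\sum\nu_i\geq n|J|^{(n-1)/n}$, we conclude that $\int_M\sum(\nu_i-1)^2\to0$.

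For $\phi\in C^0(M)$ and a regular value $y$ of $f$ put $T_\theta\phi(y)=\sum_{f(x)=y}\operatorname{sign}J(x)\,\phi(x)$. For smooth $\phi$ and an $(n-1)$--form $\omega$ on $Y$, Stokes' theorem and the convergence just proved give
\begin{equation}\label{e:BV}
\Big|\int_YT_\theta\phi\ d\omega\Big|=\Big|\int_Md\phi\wedge f^*\omega\Big|\leq\int_Y|\omega|\,T_\theta|d\phi|\dvol_h+o(1)\max|d\phi|\max|\omega| \ .
\end{equation}
Also $\|T_\theta\phi\|_{L^1}\leq C\max|\phi|$. So $T_\theta\phi$ is bounded in $BV$ for smooth $\phi$. Along a subsequence it converges in $L^1$ for every continuous $\phi$, and almost everywhere for a countable dense set of $\phi$.

The number of preimages of a regular value is at least $d$, and its integral $\int_M|J|$ tends to $d\Vol(Y,h)$. Along a further subsequence, almost every $y$ eventually has exactly $d$ preimages, all of positive sign. The limit of $T_\theta\phi$ therefore has the form $T\phi(y)=\int\phi\,d\mu_y$, where $\mu_y$ is a sum of $d$ Dirac masses. Since $J\to1$, the measure $\int_Y\mu_y\dvol_h$ is the volume measure of $g$. By~\eqref{e:BV},
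\begin{equation}\label{e:Lip}
|d(T\phi)|\leq T|d\phi|
\end{equation}
almost everywhere, for smooth $\phi$. In particular $T\phi$ is Lipschitz, and $\mu_y$ extends to a continuous family of sums of $d$ Dirac masses, defined for all $y\in Y$.

Suppose $\mu_y(\{x\})=m>0$. For $y'$ near $y$, exactly $m$ points of $\mu_{y'}$ lie near $x$, counted with multiplicity, and the others stay away from $x$. Let $q\geq2$ be even, and let $\phi$ be $\dist(x,\cdot)^q$, cut off so that it vanishes near those other points. By~\eqref{e:Lip} and H\"older's inequality, $(T\phi)^{1/q}$ is $m^{1/q}$--Lipschitz on a ball around $y$ that does not depend on $q$. It vanishes at $y$. Letting $q\to\infty$, we see that the $m$ points lie within distance $\dist(y,y')$ of $x$.

For any finite set of points $y$ and all small $r$, it follows that
$$
\Vol B(x,r)\geq\sum_y\mu_y(\{x\})\Vol B(y,r) \ .
$$
Letting $r\to0$ shows that every $x$ belongs to at most one $\mu_y$, with multiplicity one. Hence $\hat Y=\{(x,y)\ \vert\ \mu_y(\{x\})>0\}$ is a $d$--sheeted covering of $Y$. We give it the lifted metric. The projection $\hat Y\to M$ is injective and $1$--Lipschitz. Its image is compact and has full measure, so it is a homeomorphism. A $1$--Lipschitz map of degree $\pm1$ between closed Riemannian manifolds of the same dimension and volume is an isometry~\cite[Appendix~C]{BCG}. This completes the proof.
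\end{proof}

Taking the identity map we obtain Schoen's conjecture in dimensions four and five, in a more general form.

\begin{cor}\label{c:Schoen}
Let $(Y,h)$ be an Einstein manifold of dimension $4$ or $5$ with $K_h\leq0$ and $s_h<0$. Every metric $g$ on $Y$ with $s_g\geq s_h$ satisfies $\Vol(Y,g)\geq\Vol(Y,h)$. If $K_h<0$, then equality holds only if $g$ is isometric to $h$. The Yamabe invariant of $Y$ is $s_h\Vol(Y,h)^{2/n}$.
\end{cor}
\begin{proof}
The statements about volume follow from $s_g^-\leq|s_h|=\kappa_h$ and Theorem~\ref{t:degree}. Every conformal class on $Y$ contains a metric $g$ of constant negative scalar curvature, and its Yamabe constant is $-\|s_g\|_{L^{n/2}}$. By~\eqref{e:degree} this is largest for $g=h$.
\end{proof}

Besides the locally symmetric spaces, Corollary~\ref{c:Schoen} applies to the negatively curved Einstein metrics of Fine and Premoselli~\cite{FP}.

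\section{Einstein metrics on four-manifolds}\label{s:Einstein}

We write $Ric_0$ for the trace-free Ricci tensor, with its usual tensor norm.

\begin{thm}\label{t:Einstein}
Every Riemannian metric $g$ on a closed oriented $4$--manifold $X$ satisfies
\begin{equation}\label{e:all}
\chi(X)+\frac{1}{16\pi^2}\int_X|Ric_0|^2\dvol_g\geq\frac32|\sigma(X)|+\frac{1}{192\pi^2}\kappa(X) \ .
\end{equation}
If $X$ admits an Einstein metric, then
\begin{equation}\label{e:Einstein}
\chi(X)\geq\frac32|\sigma(X)|+\max\left\{\frac{1}{108\pi^2}\lambda(X)^4 \ , \ \frac{1}{192\pi^2}\kappa(X)\right\} \ .
\end{equation}
\end{thm}

\begin{rem}
Suppose $X$ has a map of degree one to a non-positively curved Einstein manifold $Y$ which induces an isomorphism of fundamental groups. By homological invariance, $\lambda(X)=\lambda(Y)$ and $\kappa(X)=\kappa(Y)$. By~\eqref{e:Bishop} the second entry of the maximum is then at least the first, and it is strictly larger unless $Y$ has constant curvature. If $Y$ is real hyperbolic the two entries agree, and~\eqref{e:all} extends~\eqref{e:K} from Einstein metrics to all metrics on $X$, with the same constant.
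\end{rem}

\begin{proof}[Proof of Theorem~\ref{t:Einstein}]
The Gauss--Bonnet and signature formulas, cf.~\cite{besse}, are
\begin{align*}
\chi(X)&=\frac{1}{8\pi^2}\int_X\Big(\frac{s_g^2}{24}+|W_+|^2+|W_-|^2-\frac12|Ric_0|^2\Big)\dvol_g \ ,\\
\sigma(X)&=\frac{1}{12\pi^2}\int_X\big(|W_+|^2-|W_-|^2\big)\dvol_g \ .
\end{align*}
They imply
\begin{equation}\label{e:GB}
\chi(X)+\frac{1}{16\pi^2}\int_X|Ric_0|^2\dvol_g\geq\frac32|\sigma(X)|+\frac{1}{192\pi^2}\int_Xs_g^2\dvol_g \ .
\end{equation}
By Theorem~\ref{t:degree} the last integral is at least $\kappa(X)$. This proves~\eqref{e:all}, and with it the part of~\eqref{e:Einstein} involving $\kappa$. The part involving $\lambda$ is Kotschick's theorem~\eqref{e:K}.
\end{proof}

The table in Section~\ref{s:chain} now gives the following improvement of Sambusetti's obstruction~\cite{S}, cf.~\cite[Corollary~3]{K}.

\begin{cor}\label{c:cx}
Let $X$ be a closed oriented Einstein $4$--manifold with a map of degree $d\neq0$ to $Y$.

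If $Y$ is complex hyperbolic, then
\begin{equation}\label{e:cx}
\chi(X)\geq\frac32|\sigma(X)|+\frac12|d|\,\chi(Y) \ .
\end{equation}
Equality holds if and only if every Einstein metric makes $X$ homothetic to a $|d|$--sheeted Riemannian covering of $Y$.

If $Y$ is covered by the product of two hyperbolic planes, then
$$
\chi(X)\geq\frac32|\sigma(X)|+\frac13|d|\,\chi(Y) \ .
$$
\end{cor}
\begin{proof}
The integral $\int_Ys_h^2\dvol_h$ equals $96\pi^2\chi(Y)$ in the first case and $64\pi^2\chi(Y)$ in the second. This gives the inequalities. By~\eqref{e:GB}, equality in~\eqref{e:cx} implies equality in~\eqref{e:degree} for every Einstein metric on $X$, and we apply the rigidity statement of Theorem~\ref{t:degree}. Conversely, coverings give equality because $\chi(Y)=3|\sigma(Y)|$.
\end{proof}

\begin{cor}\label{c:examples}
Let $Y$ be a closed complex hyperbolic surface with its complex orientation. For $k\geq1$, no smooth closed manifold homotopy equivalent to $X_k=Y\#k\,\mathbb{C}P^2$ admits an Einstein metric. A closed Einstein manifold homotopy equivalent to $Y$ is homothetic to $Y$.
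\end{cor}
\begin{proof}
For every $k\geq0$ there is a map $X_k\to Y$ of degree one, and $\chi(X_k)-\frac32|\sigma(X_k)|=\frac12\chi(Y)-\frac k2$. Now apply Corollary~\ref{c:cx}.
\end{proof}

Since $\lambda(X_k)=\lambda(Y)$, the manifold $X_k$ satisfies~\eqref{e:K} strictly whenever $k<\frac{17}{81}\chi(Y)$. This range becomes arbitrarily long when $Y$ is replaced by finite coverings. For manifolds diffeomorphic to $Y$, the last statement of Corollary~\ref{c:examples} is LeBrun's theorem~\cite{L1}. His proof uses the Seiberg--Witten invariants of the standard smooth structure.

We close with two statements that we have not been able to prove. The first is Theorem~\ref{t:degree} for $n\geq6$. Proposition~\ref{p:Bochner} holds in all dimensions, but Lemma~\ref{l:Q} does not. To see this, let $a_1=\dots=a_4=0$, let the other $a_i$ tend to infinity, and let the only non-zero components of $S$ be $S^1_{ii}=\frac14$ for $i\leq4$ and $S^1_{ii}=-1/((n-4)p_i)$ for $i>4$. Then $\tau=0$ and $|S|^2\to\frac14$, while $Q\to\frac{1}{n-4}-\frac12$.

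The second is the inequality
$$
\int_M(s_g^-)^{n/2}\dvol_g\geq\Big(\frac{n}{n-1}\Big)^{n/2}\lambda(M)^n
$$
for all $M$. In dimension four it would allow the entropy term in~\eqref{e:all} for every $X$. For $n\leq5$, Theorem~\ref{t:degree} and Bishop's inequality prove it when $M$ has the fundamental group and the fundamental class of a non-positively curved Einstein manifold. A general proof cannot simply substitute scalar curvature for Ricci curvature in Bishop's inequality: Kazaras, Song and Xu~\cite{KSX} have found metrics on hyperbolic three-manifolds with $s_g\geq-6$ and $\lambda(M,g)>2$.

\bigskip

\end{document}
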